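\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\un}{\mathbf{1}}
\DeclareMathOperator{\meas}{meas}
\newcommand{\step}[1]{\par\medskip\noindent{\em #1}\par\smallskip\noindent}

\title[Spherical galactic models are ground states]
{Spherical galactic models are ground states: a short proof of orbital stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

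\begin{document}

\begin{abstract}
Lemou, M\'ehats and Rapha\"el proved that the compactly supported steady states of the gravitational Vlasov-Poisson system which decrease with the microscopic energy are orbitally stable, with no symmetry imposed on the perturbation. Their proof is local and rests on an Antonov type inequality for a Hessian. We give a short proof in which nothing is linearized. Slicing the distribution function along its level sets turns the galaxy into a mixture of polytropic gases. The inequalities of Riesz and Jensen then show that the steady state is the {\it global} minimizer of the Hamiltonian among its rearrangements, unique up to translation, and stability follows. The profile of the steady state need only be continuous and nonincreasing.
\end{abstract}

\maketitle


\section{Introduction and main results}

\subsection{The gravitational Vlasov-Poisson system}

A collisionless galaxy is described by a distribution function $f(t,x,v)\geq0$, with $x,v\in\RR^3$, which solves
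\begin{equation}\label{vp}
\partial_tf+v\cdot\nabla_xf-\nabla\phi_f\cdot\nabla_vf=0,\qquad f(0)=f_0,
\end{equation}
where
$$
\rho_f=\int_{\RR^3}f\,dv,\qquad \phi_f=-\frac1{4\pi|x|}*\rho_f.
$$
On the energy space
$$
\calE=\{f\geq0:\ f\in L^1\cap L^\infty(\RR^6),\ |v|^2f\in L^1(\RR^6)\}
$$
one defines the Hamiltonian and the volumes of the level sets by
$$
\calH(f)=\frac12\int_{\RR^6}|v|^2f-\frac12\int_{\RR^3}|\nabla\phi_f|^2,
\qquad \mu_f(s)=\meas\{f>s\}\quad(s>0).
$$
The term {\it weak solution} has the same meaning here as in \cite{LMR}. It refers to the global renormalized solutions \cite{Ars,HH,DL} issued from $f_0\in\calE$, which obey
\begin{equation}\label{conservation}
\forall t\geq0,\qquad f(t)\in\calE,\qquad \mu_{f(t)}=\mu_{f_0},\qquad \calH(f(t))\leq\calH(f_0).
\end{equation}
No other property of the flow will be used.

\subsection{Previous results}

Spherical models are the steady states $Q=F(e)$, where $e=\frac{|v|^2}2+\phi_Q(x)$. Their linear stability for decreasing $F$ goes back to Antonov \cite{Ant} and to Doremus, Feix and Baumann \cite{DFB}. Nonlinear stability was first obtained for the models that minimize an energy-Casimir functional, see \cite{Wol,GR1,Rein}. The King model was then treated under radial perturbations in \cite{GR2,GL}, and general decreasing models, again under radial perturbations, in \cite{LMR0}.

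The symmetry assumption on the perturbation was removed by Lemou, M\'ehats and Rapha\"el \cite{LMR}. They study the minimization of $\calH$ under the constraint $\mu_f=\mu_Q$, a problem which comes from the physics literature \cite{WZS,Aly}, and show that $Q$ is a {\it local} minimizer. To do so they rearrange $f$ with respect to its own microscopic energy, expand the resulting functional of $\phi_f$ to second order, and prove a new Antonov type inequality for its Hessian. Modulation of the translation parameter, a compactness argument and a bootstrap in time complete their proof; see also the exposition \cite{Mou}. Lemou \cite{Lem} later replaced the compactness argument for $f$ by a quantitative rearrangement inequality, keeping the local analysis of the potential.

\subsection{Statement of the results}

We make the following assumption throughout.

\medskip
\noindent{\bf (A)} {\it The function $Q\geq0$ is continuous, compactly supported and not identically zero, and
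$$
Q(x,v)=F\Big(\frac{|v|^2}2+\phi_Q(x)\Big)\quad\mbox{on }\RR^6,
$$
where $F:\RR\to\RR_+$ is continuous, nonincreasing, and vanishes on $[e_0,+\infty)$ for some $e_0<0$.}

\medskip
The purpose of this paper is to give a short proof of the main theorem of \cite{LMR}, in the following form.

\begin{theorem}[Orbital stability]\label{thm}
Assume {\rm(A)}. For every $M>0$ and $\eps>0$ there is $\eta>0$ with the following property. If $f_0\in\calE$ satisfies
\begin{equation}\label{data}
\|f_0-Q\|_{L^1}\leq\eta,\qquad \calH(f_0)\leq\calH(Q)+\eta,\qquad \|f_0\|_{L^\infty}\leq\|Q\|_{L^\infty}+M,
\end{equation}
and $f(t)$ is any weak solution of \eqref{vp}, then for each $t\geq0$ there is $z(t)\in\RR^3$ such that
$$
\big\|(1+|v|^2)\big(f(t,x,v)-Q(x-z(t),v)\big)\big\|_{L^1(\RR^6)}\leq\eps.
$$
\end{theorem}

We derive it from a variational statement in which $f$ is not assumed to be close to $Q$.

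\begin{theorem}[Spherical models are ground states]\label{ground}
Assume {\rm(A)}.
\begin{itemize}
\item[(i)] If $f\in\calE$ and $\mu_f=\mu_Q$, then $\calH(f)\geq\calH(Q)$. Equality holds only if $f$ is a translate of $Q$ in the variable $x$.
\item[(ii)] If a sequence $f_n\in\calE$ is bounded in $L^\infty$ and satisfies
\begin{equation}\label{minseq}
\int_0^\infty|\mu_{f_n}-\mu_Q|\,ds\to0,\qquad \limsup_{n\to\infty}\calH(f_n)\leq\calH(Q),
\end{equation}
then
$$
\inf_{z\in\RR^3}\int_{\RR^6}(1+|v|^2)\,|f_n(x,v)-Q(x-z,v)|\,dx\,dv\to0.
$$
\end{itemize}
\end{theorem}

\medskip
\noindent{\it Comments on Theorems \ref{thm} and \ref{ground}.}

\medskip
\noindent{\it 1. On assumption {\rm(A)}.} In \cite[Theorem 1.2]{LMR}, $F$ is in addition of class $\calC^1$ with $F'<0$ on $(-\infty,e_0)$. Theorem \ref{thm} therefore contains that result. As in \cite{LMR}, we work with a radial potential $\phi_Q$. This is no restriction: by a classical symmetry theorem, recalled in Appendix \ref{app}, it follows from (A) after a translation.

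\medskip
\noindent{\it 2. Global minimality.} For minimizers of an energy-Casimir functional, the inequality in (i) is immediate. For general $F$ we know only of the local versions in \cite{LMR,Lem}. Having the global statement is what makes modulation, continuity in time and the bootstrap unnecessary.

\medskip
\noindent{\it 3. Tools and rates.} No lemma of \cite{LMR} and no linear stability result is used. Apart from the symmetry theorem just mentioned, the only nonelementary tool is the Riesz rearrangement inequality with its equality case. Like the proof in \cite{LMR}, ours does not say how $\eta$ depends on $\eps$. For quantitative bounds, see \cite{Lem}.

\subsection{Strategy of the proof}

There are three steps.

\medskip
\noindent{\bf Step 1.} Slicing into layers.

\smallskip
\noindent For each level $s>0$, let $\sigma_s(x)=\meas\{v:f(x,v)>s\}$. We regard $\sigma_s$ as the density of a gas, which we call a layer. Its mass is $\mu_f(s)$, so the constraint $\mu_f=\mu_Q$ is linear in $\sigma$. Moreover $\rho_f=\int\sigma_s\,ds$, and the kinetic energy is at least $\kappa\iint\sigma^{5/3}$ for an explicit constant $\kappa$. Hence $\calH(f)$ dominates the energy $\calG(\sigma)$ of a mixture of polytropic gases which interact through gravity alone. The layers $q_s$ of $Q$ form a hydrostatic equilibrium of this mixture.

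The slicing is a continuous version of the multiple water-bag description, which was used for linear stability in \cite{GDB} (see \cite[Section 5.5]{PA}). The elimination of $v$ is, layer by layer, the reduction used for energy-Casimir functionals in \cite{Wol,Rein}.

\medskip
\noindent{\bf Step 2.} The equilibrium minimizes $\calG$.

\smallskip
\noindent By the Riesz inequality we may assume that each layer is radial. It is then the image of $q_s$ under a radial map $r\mapsto T_s(r)$. For a single gas, it is known that radial transport, Jensen's inequality and the hydrostatic equation together show that an equilibrium is a global minimizer. We take this argument from Calvez and Carrillo \cite{CC} and Calvez, Carrillo and Hoffmann \cite{CCH}; a related computation for gaseous stars is in \cite[Section 8]{CL}.

In a mixture, shells of different layers may cross. Our main observation is that such crossings have a favourable sign. Two shells of radii $T$ and $T'$ interact through $1/\max(T,T')$, which is at most $1/T$ and at most $1/T'$. We are thus free to keep the radius of the shell that is the outer one {\it in the steady state}. This decouples the layers, and leaves a perfect square as a lower bound for $\calG(\sigma)-\calG(q)$.

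\medskip
\noindent{\bf Step 3.} Compactness and return to phase space.

\smallskip
\noindent The square prevents the symmetrized layers of a minimizing sequence from losing mass at infinity. Splitting the Newtonian kernel, as Burchard and Guo do in \cite{BG}, transfers this property to translates of the original layers, which then converge weakly to $q$. Strong convergence of the distribution functions follows from the bathtub principle, which plays the same role in \cite{LMR,Lem}. Stability is deduced by the usual contradiction argument \cite{CaL}.

\medskip
Sections \ref{sec2} and \ref{sec3} carry out the first two steps. Section \ref{sec4} establishes compactness for the layers, and Section \ref{sec5} concludes the proof of both theorems.


\section{Reduction to a functional of the layer densities}\label{sec2}

In this section we define $\calG$, compare it with $\calH$, and describe the layers of $Q$. We fix a number $\Lambda\geq\|Q\|_{L^\infty}$. Constants $C$ depend only on $Q$ and $\Lambda$. We write $B_r=\{x\in\RR^3:|x|<r\}$ and identify radial functions with their profiles.

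\subsection{The energy of a mixture}

Let $\Omega=(0,\Lambda)\times\RR^3$, and let $\calX$ be the set of nonnegative functions in $L^1\cap L^{5/3}(\Omega)$. For $\sigma\in\calX$ we put
$$
\sigma_s=\sigma(s,\cdot),\qquad \rho_\sigma=\int_0^\Lambda\sigma_s\,ds,\qquad \phi_\sigma=-\frac1{4\pi|x|}*\rho_\sigma.
$$
With $\kappa=\frac3{10}\big(\frac3{4\pi}\big)^{2/3}$, we define $\calG=\calK-\calW$, where
$$
\calK(\sigma)=\kappa\int_\Omega\sigma^{5/3},\qquad
\calW(\sigma)=\frac1{8\pi}\iint\frac{\rho_\sigma(x)\rho_\sigma(y)}{|x-y|}\,dx\,dy=-\frac12\int_{\RR^3}\rho_\sigma\phi_\sigma.
$$
The kernel $1/|x|$ belongs to $L^{5/2}(B_1)$ and is bounded outside $B_1$. H\"older's inequality and the symmetry of the kernel therefore give
\begin{gather}
\|\phi_\sigma\|_{L^\infty}\leq C\big(\|\sigma\|_{L^1}+\|\sigma\|_{L^{5/3}}\big),\label{phibound}\\
|\calW(\sigma)-\calW(\tilde\sigma)|\leq\tfrac12\|\phi_\sigma+\phi_{\tilde\sigma}\|_{L^\infty}\|\sigma-\tilde\sigma\|_{L^1}.\label{Wlip}
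\end{gather}
In particular,
\begin{equation}\label{coercive}
\calG(\sigma)\geq\kappa\|\sigma\|_{L^{5/3}}^{5/3}-C\|\sigma\|_{L^1}\big(\|\sigma\|_{L^1}+\|\sigma\|_{L^{5/3}}\big),
\end{equation}
so upper bounds on $\calG(\sigma)$ and $\|\sigma\|_{L^1}$ imply a bound on $\|\sigma\|_{L^{5/3}}$.

\begin{lemma}[Slicing]\label{slicing}
Let $f\in\calE$ with $\|f\|_{L^\infty}\leq\Lambda$, and define $\sigma=\sigma[f]$ by
$$
\sigma(s,x)=\meas\{v\in\RR^3:f(x,v)>s\}.
$$
Then $\sigma\in\calX$ and
$$
\int_{\RR^3}\sigma_s\,dx=\mu_f(s),\qquad
\calH(f)=\frac12\int_{\RR^6}|v|^2f-\calW(\sigma)\geq\calG(\sigma).
$$
The inequality is an equality if all the sets $\{v:f(x,v)>s\}$ are balls centered at the origin, possibly empty.
\end{lemma}

\begin{proof}
Since $f=\int_0^\Lambda\un_{\{f>s\}}\,ds$, Fubini's theorem gives the mass of $\sigma_s$ and the identity $\rho_\sigma=\rho_f$. Hence $\calW(\sigma)=\frac12\int|\nabla\phi_f|^2$. Among the sets $A\subset\RR^3$ of volume $V$, the integral $\frac12\int_A|v|^2dv$ is smallest for the centered ball, for which it equals $\kappa V^{5/3}$. Applying this to $A=\{v:f(x,v)>s\}$ and integrating over $\Omega$, we get $\frac12\int|v|^2f\geq\calK(\sigma)$.
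\end{proof}

\subsection{The layers of $Q$ are in hydrostatic equilibrium}

Let $q=\sigma[Q]$. Since $\phi_Q$ is radial and of class $\calC^1$, the Poisson equation reads
\begin{equation}\label{gauss}
4\pi r^2\phi_Q'(r)=\int_0^\Lambda\!\!\int_{B_r}q\,dy\,ds\geq0.
\end{equation}
By (A), for each $s>0$ we have $\{F>s\}=(-\infty,E_s)$ with $E_s\in[-\infty,e_0]$. Setting $u(s,x)=(E_s-\phi_Q(x))_+$, we obtain
\begin{equation}\label{levelQ}
Q(x,v)>s\iff\frac{|v|^2}2<u(s,x).
\end{equation}

\begin{lemma}[Layers of the steady state]\label{layersQ}
The functions $q$ and $u$ are bounded on $\Omega$ and vanish outside a bounded set. Each $q_s$ is radial, continuous and nonincreasing, and $\{q_s>0\}$ is a ball $B_{R_s}$, which is nonempty exactly when $s<\|Q\|_{L^\infty}$. Moreover $\calH(Q)=\calG(q)$ and
\begin{equation}\label{hydro}
\int_r^{R_s}q_s(\xi)\,\phi_Q'(\xi)\,d\xi=\frac{2\kappa}3\,q_s(r)^{5/3},\qquad 0\leq r<R_s.
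\end{equation}
\end{lemma}

\begin{proof}
By \eqref{levelQ} we have $q=\frac{4\pi}3(2u)^{3/2}$, that is, $u=\frac{5\kappa}3q^{2/3}$. The qualitative statements follow, because $Q$ is continuous with compact support and $\phi_Q$ is nondecreasing. The equality case of Lemma \ref{slicing} gives $\calH(Q)=\calG(q)$. Finally, $\partial_ru=-\phi_Q'$ on $(0,R_s)$ and $u(s,R_s)=0$. The left side of \eqref{hydro} is therefore $\frac25qu=\frac{2\kappa}3q^{5/3}$.
\end{proof}


\section{Study of the reduced functional $\calG$}\label{sec3}

We now minimize $\calG$ over the mixtures whose layers have the same masses as those of $Q$:
$$
\calA=\Big\{\sigma\in\calX:\ \int_{\RR^3}\sigma_s\,dx=\mu_Q(s)\ \mbox{ for a.e. }s\in(0,\Lambda)\Big\}.
$$
We always choose Borel representatives for which the constraint holds for every $s$.

\begin{proposition}[Global minimality of $q$]\label{minimal}
Every $\sigma\in\calA$ satisfies $\calG(\sigma)\geq\calG(q)$. If equality holds, there is $z\in\RR^3$ such that $\sigma(s,x)=q(s,x-z)$ a.e.\ in $\Omega$.
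\end{proposition}

We treat radial layers first, and then symmetrize.

\subsection{A comparison inequality for radial layers}

Let $\sigma\in\calA$ be such that each $\sigma_s$ is radial and nonincreasing. The function $t\mapsto\int_{B_t}\sigma_s$ is continuous, and it is strictly increasing as long as it is smaller than $\mu_Q(s)$. For $0<r<R_s$, there is thus a unique $T_s(r)\in(0,\infty)$ such that
\begin{equation}\label{defT}
\int_{B_{T_s(r)}}\sigma_s\,dx=\int_{B_r}q_s\,dy.
\end{equation}
On the bounded set $D=\{(s,y)\in\Omega:0<|y|<R_s\}$, we define the density at the displaced shell by
$$
\tau(s,y)=\sigma_s\big(T_s(|y|)\big)\in(0,\infty).
$$
The functions $T$ and $\tau$ are Borel, since $T_s(r)>t$ is equivalent to $\int_{B_t}\sigma_s<\int_{B_r}q_s$. By \eqref{defT}, the increasing map $T_s$ sends the radial mass distribution of $q_s$ to that of $\sigma_s$. In other words, for every Borel function $\beta\geq0$,
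\begin{equation}\label{push}
\int_{\RR^3}\beta(|x|)\,\sigma_s(x)\,dx=\int_{B_{R_s}}\beta\big(T_s(|y|)\big)\,q_s(y)\,dy.
\end{equation}
The choices $\beta=\sigma_s^{2/3}$ and $\beta=\sigma_s^{-1}\un_{(0,T_s(r))}$ give
\begin{equation}\label{lagrange}
\calK(\sigma)=\kappa\int_Dq\,\tau^{2/3},\qquad \frac{4\pi}3T_s(r)^3=\int_{B_r}\frac{q_s}{\tau_s}\,dy.
\end{equation}
The next inequality is the core of the paper.

\begin{lemma}[Radial comparison]\label{radial}
For such $\sigma$,
\begin{equation}\label{square}
\calG(\sigma)-\calG(q)\geq\kappa\int_Dq\,\big(\tau^{1/3}-q^{1/3}\big)^2.
\end{equation}
\end{lemma}

\begin{proof}
We bound $\calW(\sigma)$ from above.

\step{Step 1. Decoupling of the layers.}
By Newton's theorem, the mean of $1/|x-x'|$ over the sphere $|x'|=t$ is $1/\max(|x|,t)$. Together with \eqref{push}, this yields
$$
\calW(\sigma)=\frac1{8\pi}\iint_{D\times D}\frac{q(s,y)\,q(s',y')}{\max\big(T_s(|y|),T_{s'}(|y'|)\big)}\,ds\,dy\,ds'dy'.
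$$
By symmetry, this integral is twice the integral over $\{|y'|<|y|\}$. On that set we bound the denominator from below by $T_s(|y|)$, and we integrate in $(s',y')$ using \eqref{gauss}. With $r=|y|$, we get
\begin{equation}\label{decoupled}
\calW(\sigma)\leq\int_0^\Lambda\!\!\int_0^{R_s}\frac r{T_s(r)}\,q_s(r)\,\phi_Q'(r)\,4\pi r^3\,dr\,ds.
\end{equation}

\step{Step 2. Jensen's inequality.}
The second identity in \eqref{lagrange} and the convexity of $t\mapsto t^{-1/3}$ give
\begin{equation}\label{jensen}
\frac r{T_s(r)}=\Big(\frac3{4\pi r^3}\int_{B_r}\frac{q_s}{\tau_s}\,dy\Big)^{-1/3}
\leq\frac3{4\pi r^3}\int_{B_r}\Big(\frac{\tau_s}{q_s}\Big)^{1/3}dy.
\end{equation}
We insert this in \eqref{decoupled}, where all factors are nonnegative, exchange the integrals in $r$ and $y$, and use \eqref{hydro}:
$$
\calW(\sigma)\leq3\int_D\Big(\frac\tau q\Big)^{1/3}\Big(\int_{|y|}^{R_s}q_s\,\phi_Q'\,dr\Big)ds\,dy
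=2\kappa\int_Dq^{4/3}\tau^{1/3}.
$$
With the first identity in \eqref{lagrange}, this gives
\begin{equation}\label{almost}
\calG(\sigma)\geq\kappa\int_Dq\,\big(\tau^{2/3}-2\tau^{1/3}q^{1/3}\big).
\end{equation}
When $\sigma=q$ we have $T_s(r)=r$ and $\tau=q$, so \eqref{decoupled} and \eqref{jensen} are equalities. Hence $\calG(q)=-\kappa\int_Dq^{5/3}$. Subtracting this from \eqref{almost} proves \eqref{square}.
\end{proof}

\subsection{Symmetrization of the layers}

Let $a^*$ denote the symmetric decreasing rearrangement of a function $a\geq0$ on $\RR^3$. We use the Riesz inequality and Lieb's description of its equality case, in the following form \cite[Theorems 3.7 and 3.9]{LL}.

\medskip
\noindent{\it Let $a,b\in L^1(\RR^3)$ be nonnegative, and let $k\geq0$ be radial, nonincreasing and tend to $0$ at infinity. Then
\begin{equation}\label{riesz}
\iint a(x)\,k(x-y)\,b(y)\,dx\,dy\leq\iint a^*(x)\,k(x-y)\,b^*(y)\,dx\,dy.
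\end{equation}
If $k$ is strictly decreasing and the two sides are equal, finite and nonzero, then $a=a^*(\cdot-z)$ and $b=b^*(\cdot-z)$ for one and the same $z\in\RR^3$.}

\medskip
For $\sigma\in\calA$, let $\sigma^*(s,\cdot)=(\sigma_s)^*$. Then $\sigma^*\in\calA$ and $\calK(\sigma^*)=\calK(\sigma)$. Applying \eqref{riesz} to $a=\sigma_s$, $b=\sigma_{s'}$ and integrating in $(s,s')$, we find
\begin{equation}\label{riesz2}
\iint k(x-y)\,\rho_\sigma(x)\rho_\sigma(y)\leq\iint k(x-y)\,\rho_{\sigma^*}(x)\rho_{\sigma^*}(y).
\end{equation}

\subsection{Proof of Proposition \ref{minimal}}

For $\sigma\in\calA$ we have
\begin{equation}\label{split}
\calG(\sigma)-\calG(q)=\big[\calG(\sigma^*)-\calG(q)\big]+\big[\calW(\sigma^*)-\calW(\sigma)\big].
\end{equation}
Both brackets are nonnegative, by Lemma \ref{radial} and by \eqref{riesz2} with $k=1/|x|$.

Suppose that both vanish, and let $T,\tau$ be associated with $\sigma^*$. By \eqref{square}, $\tau=q$ a.e.\ in $D$. By \eqref{lagrange}, $T_s$ is then the identity for a.e.\ $s$, so $\sigma^*=q$ by \eqref{push}. Next, for a.e.\ pair $(s,s')$ in $(0,\|Q\|_{L^\infty})^2$, equality holds in \eqref{riesz} with $a=\sigma_s$, $b=\sigma_{s'}$ and $k=1/|x|$. For such a pair, $\sigma_s=q_s(\cdot-z)$ and $\sigma_{s'}=q_{s'}(\cdot-z)$ with a common $z$. Fix one $s'$ for which this holds for a.e.\ $s$. Then $z$ is the center of mass of $\sigma_{s'}$, and so it does not depend on $s$. \qed


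\section{Compactness of minimizing sequences of $\calG$}\label{sec4}

The two brackets in \eqref{split} also control the loss of mass at infinity. This leads to the following statement.

\begin{proposition}[Compactness up to translations]\label{compact}
Let $\sigma^n\in\calA$ satisfy $\calG(\sigma^n)\to\calG(q)$. Then, along a subsequence, there are $z_n\in\RR^3$ such that
$$
\sigma^n(s,x+z_n)\rightharpoonup q\ \mbox{ weakly in }L^{5/3}(\Omega),\qquad \calW(\sigma^n)\to\calW(q).
$$
\end{proposition}

\begin{proof}
All the elements of $\calA$ have total mass $m=\|Q\|_{L^1}>0$. We write $\rho_n$ and $\phi_n$ for the density and the potential of $\sigma^n$.

\step{Step 1. Tails of the symmetrized layers.}
Let $\sigma\in\calA$, $\delta=\calG(\sigma)-\calG(q)$ and $L>0$. Each bracket in \eqref{split} is at most $\delta$. Let $T,\tau$ be associated with $\sigma^*$, and let $D_L=\{(s,y)\in D:T_s(|y|)>L\}$. Since $\sigma_s^*$ is nonincreasing and $Q$ has compact support, on $D_L$ we have
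$$
\tau\leq\frac{\mu_Q(s)}{\meas B_L}\leq CL^{-3}.
$$
Therefore, by \eqref{square},
$$
\int_{D_L}q^{5/3}\leq2\int_Dq\,\big(\tau^{1/3}-q^{1/3}\big)^2+2\int_{D_L}q\,\tau^{2/3}\leq C(\delta+L^{-2}).
$$
As $D$ is bounded, \eqref{push} and H\"older's inequality give
\begin{equation}\label{tail}
\int_{|x|>L}\rho_{\sigma^*}=\int_{D_L}q\leq C(\delta+L^{-2})^{3/5}.
\end{equation}

\step{Step 2. Tightness up to translations.}
Let $k_L(x)=\min(1,2L/|x|)$. We apply \eqref{riesz2} to the radial nonincreasing kernel $2L/|x|-k_L(x)=(2L/|x|-1)_+$, and we note that $k_L(x-y)=1$ for $x,y\in B_L$. This gives
\begin{align*}
\iint k_L(x-y)\,\rho_\sigma(x)\rho_\sigma(y)
&\geq\iint k_L(x-y)\,\rho_{\sigma^*}(x)\rho_{\sigma^*}(y)-16\pi L\big[\calW(\sigma^*)-\calW(\sigma)\big]\\
&\geq\Big(\int_{B_L}\rho_{\sigma^*}\Big)^2-16\pi L\delta.
\end{align*}
We subtract both sides from $m^2$. Since $1-k_L\geq\frac12\un_{\{|x|>4L\}}$, we obtain
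$$
\frac12\iint_{|x-y|>4L}\rho_\sigma(x)\rho_\sigma(y)\leq2m\int_{|x|>L}\rho_{\sigma^*}+16\pi L\delta.
$$
Taking $\sigma=\sigma^n$ and using \eqref{tail}, we conclude that, for every $L>0$,
\begin{equation}\label{pairs}
\limsup_{n\to\infty}\iint_{|x-y|>4L}\rho_n(x)\rho_n(y)\leq CL^{-6/5}.
\end{equation}
Fix $L_0$ for which the right side is smaller than $m^2/2$. For $n$ large, there is then a point $z_n$ such that $\int_{|x-z_n|>4L_0}\rho_n\leq m/2$. After translating $\sigma^n$, we may assume that $z_n=0$, so that $B_{4L_0}$ carries a mass at least $m/2$. Restricting \eqref{pairs} to $|y|<4L_0$ and $|x|>4L+4L_0$, we obtain
\begin{equation}\label{tight}
\lim_{L\to\infty}\ \limsup_{n\to\infty}\int_{|x|>L}\rho_n=0.
\end{equation}

\step{Step 3. Identification of the limit.}
By \eqref{coercive}, the sequence $\sigma^n$ is bounded in $L^{5/3}(\Omega)$. Along a subsequence it converges weakly to some $\sigma\geq0$, and then $\rho_n\rightharpoonup\rho_\sigma$ in $L^{5/3}(\RR^3)$. For a measurable set $I\subset(0,\Lambda)$, testing against $\un_{I\times B_L}$ and using \eqref{tight} gives $\int_{I\times\RR^3}\sigma=\int_I\mu_Q$. Hence $\sigma\in\calA$.

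For fixed $x$, the function $y\mapsto1/|x-y|$ belongs to $L^{5/2}(x+B_L)$ and is at most $1/L$ elsewhere. Since $L$ is arbitrary, $\phi_n(x)\to\phi_\sigma(x)$. The $\phi_n$ are uniformly bounded by \eqref{phibound}, so they converge strongly in $L^{5/2}(B_L)$. It follows that $\int_{B_L}\rho_n\phi_n\to\int_{B_L}\rho_\sigma\phi_\sigma$ for every $L$. With \eqref{tight} and the uniform bound on $\phi_n$, this gives $\calW(\sigma^n)\to\calW(\sigma)$.

Since $\calK$ is weakly lower semicontinuous, $\calG(\sigma)\leq\calG(q)$. By Proposition \ref{minimal}, $\sigma$ is a translate of $q$. Adding a fixed vector to the $z_n$ completes the proof.
\end{proof}


\section{Nonlinear stability of $Q$}\label{sec5}

It remains to return from the layers to the distribution function.

\subsection{Proof of Theorem \ref{ground}}

We begin with (ii). Its hypotheses pass to subsequences, so it is enough to obtain the conclusion along one subsequence. Choose $\Lambda$ larger than $\|Q\|_{L^\infty}$ and all the $\|f_n\|_{L^\infty}$, and let $\sigma^n=\sigma[f_n]$ and $\mu_n=\mu_{f_n}$. By \eqref{minseq} and Lemmas \ref{slicing} and \ref{layersQ},
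\begin{equation}\label{mass}
\|\sigma^n\|_{L^1}=\|f_n\|_{L^1}\to\|Q\|_{L^1},\qquad \limsup_{n\to\infty}\calG(\sigma^n)\leq\calG(q).
\end{equation}
In particular, $\sigma^n$ is bounded in $L^{5/3}$ by \eqref{coercive}.

\step{Step 1. Correction of the masses.}
Define
$$
\tilde\sigma^n_s=
\begin{cases}
\dfrac{\mu_Q(s)}{\mu_n(s)}\,\sigma^n_s&\mbox{if }\mu_n(s)>\mu_Q(s),\\[3mm]
\sigma^n_s+\Big(1-\dfrac{\mu_n(s)}{\mu_Q(s)}\Big)q_s&\mbox{if }\mu_n(s)<\mu_Q(s),
\end{cases}
$$
and $\tilde\sigma^n_s=\sigma^n_s$ otherwise. Then $\tilde\sigma^n\in\calA$ and
$$
\|\tilde\sigma^n-\sigma^n\|_{L^1}=\int_0^\Lambda|\mu_n-\mu_Q|\,ds\to0.
$$
The function $(\tilde\sigma^n-\sigma^n)_+$ is bounded by $\|q\|_{L^\infty}$, so it also tends to $0$ in $L^{5/3}$. Hence $\calK(\tilde\sigma^n)\leq\calK(\sigma^n)+o(1)$. Moreover $\calW(\tilde\sigma^n)-\calW(\sigma^n)\to0$ by \eqref{phibound} and \eqref{Wlip}. From \eqref{mass} and Proposition \ref{minimal} we deduce that $\calG(\tilde\sigma^n)\to\calG(q)$.

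We apply Proposition \ref{compact} to $\tilde\sigma^n$. After extracting a subsequence and translating each $f_n$ in $x$, we have $\tilde\sigma^n\rightharpoonup q$ and $\calW(\sigma^n)\to\calW(q)$. Recall that $u$ is bounded with bounded support, and that $\frac12\int|v|^2f_n=\calH(f_n)+\calW(\sigma^n)$. Therefore
\begin{equation}\label{two}
\int_\Omega u\,(q-\sigma^n)\to0,\qquad \limsup_{n\to\infty}\int_{\RR^6}|v|^2(f_n-Q)\leq0.
\end{equation}

\step{Step 2. Strong convergence of $f_n$.}
On $(0,\Lambda)\times\RR^6$, let $w(s,x,v)=u(s,x)-\frac{|v|^2}2$. By \eqref{levelQ}, the set $\{w>0\}$ equals $\{Q>s\}$, and its measure is $\|Q\|_{L^1}<\infty$. The function $w\,(\un_{\{Q>s\}}-\un_{\{f_n>s\}})$ is thus nonnegative, and it equals $w$ on $S_n=\{f_n\leq s<Q\}$. Integrating it gives
$$
0\leq\int_{S_n}w\leq\int_\Omega u\,(q-\sigma^n)+\frac12\int_{\RR^6}|v|^2(f_n-Q),
$$
so $\int_{S_n}w\to0$ by \eqref{two}. For every $\theta>0$,
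$$
\int_{\RR^6}(Q-f_n)_+=\meas S_n\leq\meas\{0<w<\theta\}+\frac1\theta\int_{S_n}w.
$$
Letting $n\to\infty$ and then $\theta\to0$, we find that $\int(Q-f_n)_+\to0$. Finally,
$$
\int(1+|v|^2)|f_n-Q|=\int(1+|v|^2)(f_n-Q)+2\int(1+|v|^2)(Q-f_n)_+.
$$
The first term on the right has a nonpositive upper limit by \eqref{mass} and \eqref{two}. The second tends to $0$ because $Q$ has compact support. This proves (ii).

\step{Step 3. Proof of {\rm(i)}.}
If $\mu_f=\mu_Q$, then $\|f\|_{L^\infty}=\|Q\|_{L^\infty}$ and $\sigma[f]\in\calA$. Hence
$$
\calH(f)\geq\calG(\sigma[f])\geq\calG(q)=\calH(Q).
$$
If equality holds, (ii) applied to the constant sequence $f$ shows that the function $z\mapsto\|f-Q(\cdot-z,\cdot)\|_{L^1}$ has infimum $0$. This function is continuous and tends to $2\|Q\|_{L^1}$ at infinity, so it vanishes somewhere. \qed

\subsection{Proof of Theorem \ref{thm}}

Suppose that the statement fails for some $M$ and $\eps$. Then there are data $f_0^n$ satisfying \eqref{data} with $\eta=1/n$, corresponding weak solutions $f^n(t)$, and times $t_n\geq0$, such that $f_n=f^n(t_n)$ satisfies
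\begin{equation}\label{far}
\inf_{z\in\RR^3}\int_{\RR^6}(1+|v|^2)\,|f_n(x,v)-Q(x-z,v)|\,dx\,dv\geq\eps.
\end{equation}
By \eqref{conservation}, we have $\|f_n\|_{L^\infty}\leq\|Q\|_{L^\infty}+M$, $\calH(f_n)\leq\calH(Q)+1/n$, and
$$
\int_0^\infty|\mu_{f_n}-\mu_Q|\,ds\leq\int_0^\infty\!\!\int_{\RR^6}\big|\un_{\{f_0^n>s\}}-\un_{\{Q>s\}}\big|\,dx\,dv\,ds=\|f_0^n-Q\|_{L^1}\leq\frac1n.
$$
Theorem \ref{ground}\,(ii) now contradicts \eqref{far}. \qed


\appendix

\section{Radial symmetry of $\phi_Q$}\label{app}

We check that (A) forces $\phi_Q$ to be radial about some point. We use the following special case of the symmetry theorems of Gidas, Ni and Nirenberg \cite{GNN} and of Li and Ni \cite{LN}.

\medskip
\noindent{\it Let $g\in\calC^1([0,\infty))$ vanish near $0$. If $U\in\calC^2(\RR^3)$ is positive, tends to $0$ at infinity and solves $-\Delta U=g(U)$, then $U$ is radial about some point.}

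\medskip
Let $U=-\phi_Q$. Since $\rho_Q$ is continuous, nonnegative, nonzero and compactly supported, $U$ is positive, of class $\calC^1$, and $O(1/|x|)$ at infinity. By (A), we have $-\Delta U=\rho_Q=g(U)$ with
$$
g(a)=4\pi\sqrt2\int_{-\infty}^{e_0}F(e)\,(e+a)_+^{1/2}\,de.
$$
This function vanishes for $a\leq|e_0|$. By Fubini's theorem, it is a primitive of the continuous function $a\mapsto2\pi\sqrt2\int_0^\infty F(\xi-a)\,\xi^{-1/2}d\xi$, so it is of class $\calC^1$. Thus $\rho_Q=g(U)$ is of class $\calC^1$ with compact support. Hence $U\in\calC^2$, and the theorem applies.


\end{document}
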